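\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\An}{\operatorname{An}}

\begin{document}

\title[Packing spanning hypertrees into Steiner triple systems]{Every large Steiner triple system can be optimally packed with almost any spanning hypertree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large Steiner triple system of order $n\equiv 3\pmod 6$ decomposes into loose Hamilton paths. It also decomposes into copies of $T$ for almost every hypertree $T$ on $n$ vertices. More generally, hypertrees on at most $n$ vertices can be packed into every Steiner triple system of order $n$ whenever their total number of edges allows it, provided that each has maximum degree at most $n^{\eps}$ and at least $n^{1-\eps}$ bare paths of length two.
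\end{abstract}

\maketitle

\section{Introduction}

Elliott and R\"odl \cite{ER} asked which hypertrees are contained in every Steiner triple system, and proposed the following answer.

\begin{conjecture}\label{conj:ER}
Every Steiner triple system on $n$ vertices contains every hypertree on at most $(1-o(1))n$ vertices.
\end{conjecture}

Arman, R\"odl and Sales \cite{ARS} confirmed this for perfect $d$-ary hypertrees, and Im, Kim, Lee and Methuku \cite{IKLM} proved it in full. Spanning hypertrees are more delicate. Goodall and de Mier \cite{GM} showed that every Steiner triple system has some spanning hypertree. However, some systems have no perfect matching \cite{BH}, and so they miss many spanning hypertrees. For matchings themselves, Montgomery \cite{M2} proved that every large system has one covering at least $n-4$ vertices.

Steiner triple systems are the complete objects among linear $3$-graphs. For graphs one knows much more than the existence of single trees: there are Walecki's Hamilton decompositions of complete graphs, their extension to regular robust expanders \cite{KO}, and the solution of Ringel's conjecture \cite{MPS,KS}. Here we prove a theorem of this strength for spanning hypertrees in an \emph{arbitrary} Steiner triple system. Related work treats perfect matchings in random systems \cite{FK,R1,R2}; for packings and decompositions by Hamilton cycles in other classes of hypergraphs see \cite{FKS,HH}.

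\begin{definition}
A \emph{hinge} of a hypertree is a vertex of degree $2$, each of whose two edges contains a vertex of degree $1$.
\end{definition}

Thus a hinge is the middle vertex of a bare path of length two.

\begin{theorem}\label{thm:main}
There are $\eps>0$ and $n_0$ with the following property. Let $S$ be a Steiner triple system on $n\ge n_0$ vertices. Let $T_1,\dots,T_q$ be hypertrees, each with at most $n$ vertices, maximum degree at most $n^{\eps}$, and at least $n^{1-\eps}$ hinges. If $\sum_c e(T_c)\le e(S)$, then $S$ contains edge-disjoint copies of $T_1,\dots,T_q$.
\end{theorem}

There is no slack in the number of vertices or in the number of edges. A spanning hypertree has $(n-1)/2$ edges and $e(S)=n(n-1)/6$, so the number of copies below is optimal.

\begin{corollary}\label{cor:main}
Let $n$ be large, and let $T$ be the loose path on $n$ vertices. Then every Steiner triple system on $n$ vertices contains $\lfloor n/3\rfloor$ edge-disjoint copies of $T$, which form a decomposition if $3\mid n$. The same holds for a $1-o(1)$ proportion of all labelled hypertrees $T$ on $n$ vertices.
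\end{corollary}

\begin{remark}\label{rem:sharp}
Neither hypothesis on the shape of the hypertrees can be omitted. Two spanning hyperstars always share an edge, so some degree bound is needed. Next, let $T$ be the perfect $1$-ary hypertree of even height $h\ge2$, in the notation of \cite{ARS}. It has $2^{h+1}-1$ vertices, maximum degree $2$, and a matching that covers everything but the root. In the system of zero-sum triples on $\mathbb F_2^{h+1}\setminus\{0\}$ the vertices sum to zero. The root of a copy of $T$ would therefore be $0$, so there is no copy.
\end{remark}

\section{Preliminaries}

A \emph{hypertree} is a $3$-graph built from a single vertex by repeatedly adding an edge with exactly one old vertex. In a \emph{Steiner triple system} $S$ on a vertex set $V$, any two distinct vertices $x,y$ lie in exactly one edge, whose third vertex we denote by $x\circ y$. We put $x\circ x=x$, so that $x\circ y=y\circ x$ and $x\circ(x\circ y)=y$ always hold. We write $a=b\pm c$ for $|a-b|\le c$, assume that $n$ is large, and omit roundings where they do not matter.

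We use two known results. The first is the version of the R\"odl nibble due to Ehard, Glock and Joos \cite[Theorem 1.2]{EGJ}.

\begin{theorem}\label{thm:EGJ}
Let $r\ge2$, $0<a<1$, $b=a/(50r^2)$, and let $D$ be large. Let $H$ be an $r$-graph with degrees at most $D$, codegrees at most $D^{1-a}$, and at most $\exp(D^{b^2})$ edges. Consider at most $\exp(D^{b^2})$ functions $\omega:E(H)\to\mathbb R_{\ge0}$, each with $\omega(E(H))\ge D^{1+a}\max\omega$. Then $H$ has a matching $M$ such that $\omega(M)=(1\pm D^{-b})\,\omega(E(H))/D$ for all of them.
\end{theorem}

The second is Montgomery's template \cite[Lemma 2.8]{M1}.

\begin{theorem}\label{thm:template}
For large $m$ there is a bipartite graph of maximum degree at most $40$, with classes $X$ and $Y\sqcup Z$, where $|X|=3m$ and $|Y|=|Z|=2m$, in which $X$ can be perfectly matched to $Y\cup Z'$ for every $Z'\subset Z$ of size $m$.
\end{theorem}

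We need a weighted form of Theorem~\ref{thm:EGJ}.

\begin{lemma}\label{lem:match}
For all $r\in\mathbb N$ and $0<\theta_0<1/8$ there is $\gamma_0>0$ such that the following holds. Let $H$ be a multi-hypergraph with at most $n^r$ edges, all nonempty and of size at most $r$. Let $w\ge0$ be edge weights whose sum is at most $1$ at each vertex and at most $n^{-\theta_0}$ at each pair of vertices. Given at most $n^r$ functions $\omega:E(H)\to[0,n^{-1/2}]$, there is a matching $M$ such that each of them satisfies
\[
\omega(M)=(1\pm n^{-\gamma_0})\sum_e w(e)\omega(e)\pm n^{-1/3}.
\]
\end{lemma}

\begin{proof}
Add $\lceil n^{1/8}\rceil$ isolated one-vertex edges on which $w=1$ and every $\omega$ equals $n^{-1/2}$. Put $D=n^{r+1}$. Replace each edge $e$ by $\lfloor Dw(e)\rfloor$ copies, each enlarged to size $r+1$ with private vertices. Theorem~\ref{thm:EGJ} applies with $D^a=n^{\theta_0}$, since the added edges ensure $\omega(E)\ge D^{1+a}\max\omega$. The added edges and the rounding contribute $O(n^{-3/8})$.
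\end{proof}

The next lemma is an elementary relative of polynomial concentration \cite{KV}.

\begin{lemma}\label{lem:conc}
Fix $\theta,C>0$ and put $\kappa=n^{-\theta}$. Give the elements $\xi$ of a finite set $\Omega$ independent random labels. Let
\[
Z=\sum_i w_i\prod_{\xi\in A_i}m_{i,\xi}
\]
be a finite sum, where $w_i\ge0$, $A_i\subset\Omega$, $|A_i|\le C\log n$, and $m_{i,\xi}\in[0,\kappa^{-1/2}]$ is a function of the label of $\xi$ with mean $1$. Suppose that $\sum_{i:A_i\supset B}w_i\le C\kappa^{|B|}$ for all $B\subset\Omega$. Then $Z=\sum_iw_i\pm\kappa^{1/10}$, except with probability smaller than any fixed power of $1/n$.
\end{lemma}

\begin{proof}
Fix $r$ and expand $\EE(Z-\EE Z)^{2r}$ over $2r$-tuples of indices. A tuple contributes only if each of its sets meets another one. Such a tuple can be reordered so that at least $r$ of its sets meet an earlier one. Its contribution is at most $4^r\prod w_i\kappa^{-|A_i\cap U_i|/2}$, where $U_i$ is the union of the sets before $A_i$. If $|U|=O(\log n)$, then
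\[
\sum_{i:A_i\cap U\ne\emptyset}w_i\kappa^{-|A_i\cap U|/2}\le C\bigl((1+\kappa^{1/2})^{|U|}-1\bigr)=O(\kappa^{1/2}\log n).
\]
As $\sum_iw_i\le C$, the moment is $O_r((\kappa^{1/2}\log n)^r)$. Apply Markov's inequality with $r$ large.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Proof Idea}

Think of $c\in[q]$ as a \emph{colour}, and call a pair $(x,c)\in V\times[q]$ a \emph{slot}. A packing must use each element of
\[
\Omega=E(S)\cup(V\times[q])
\]
at most once. We use the absorbing method \cite{RRS}.

A triangle in $S$ offers two routes for a bare path of length two with given ends. Changing the route exchanges one edge and one slot. The main new idea is to combine boundedly many triangles, of different colours, so that all these exchanges cancel except one. This works in every Steiner triple system. It lets us exchange two slots of one colour, or two intersecting edges, and change nothing else. With Theorem~\ref{thm:template} we obtain an absorber for the edges of $S$ and one for the slots of each colour.

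Embedding the absorbers greedily would create an irregularity larger than they can absorb. So we build them into the hypertrees and embed everything together.
\begin{itemize}
\item A very small skeleton is embedded greedily.
\item We partition $\Omega$ at random, as is done with the vertex set in \cite{ARS}. Almost everything else is embedded by Lemma~\ref{lem:match}, in rounds that use different classes.
\item A few paths that were held back cover the unused elements. The embedding is finished with elements borrowed from the absorbers, which then give them up.
\end{itemize}

\subsection{Auxiliary Lemmas}

A set $F\subset\Omega$ is \emph{$\alpha$-sparse} if each vertex lies in at most $\alpha n$ edges and at most $\alpha n$ slots of $F$, and each colour lies in at most $\alpha n$ slots of $F$.

\medskip\noindent\textbf{Plans.}
We describe configurations symbolically before embedding them. A \emph{plan} is a finite sequence of \emph{pieces}. A piece has some \emph{new points}, and some \emph{anchors}, which are new points of earlier pieces. A new point is either \emph{free} or defined as the product $a\circ b$ of two points already in the piece. A piece also has some \emph{lines} $ab=\{a,b,a\circ b\}$. We use the two identities for $\circ$ when naming points and lines.

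Each point carries a set of colours. The \emph{positions} of a piece are its lines and the pairs $(a,c)$, where $a$ is a new point and $c$ is a colour of $a$. The \emph{parents} of a piece are the pieces in which its anchors are new. This defines ancestors and descendants.

An \emph{outcome} of a piece assigns vertices of $S$ to its free points. Once the anchors have values, an outcome gives a value to every point and position of the piece. A set of positions is \emph{proper} if their values are distinct elements of $\Omega$; in particular, each of its lines consists of three distinct vertices.

There are three kinds of pieces. A \emph{path} of length $\ell\in\{0,\dots,7\}$ has points $a_0,\dots,a_\ell$ and $a_{i-1}\circ a_i$, and lines $a_{i-1}a_i$. The $a_i$ are free, except that $a_0$ may be an anchor if $\ell\ge1$, and both $a_0,a_\ell$ may be anchors if $\ell\ge3$. In the last case the path is a \emph{connector}. The other two kinds, \emph{switchers} and \emph{selectors}, are defined in the next proof.

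A \emph{bridge} of colour $c$ is specified by two points $a,a'$, its \emph{ends}. To lay it through a point $z$ means to let it occupy the lines $az,za'$ and the positions of colour $c$ at their five points. A \emph{state} of a family of bridges lays all of them on disjoint sets of positions. Later each bridge will represent the two edges at a hinge of $T_c$.

The next lemma uses \emph{auxiliary colours}. For now these are distinct symbols; later they are replaced by elements of $[q]$.

\begin{lemma}\label{lem:absorber}
Let $m$ be large and $0\le h\le m$. There is a plan with $O(m)$ pieces, $O(m)$ bridges and $m+h$ \emph{flexible} positions such that, for any $h$ flexible positions, some state occupies exactly all other positions.

The flexible positions can be required to be all of a given colour $c$, or all to be lines, and they belong to paths without anchors. Every point lies on $O(1)$ lines and has at least one and at most $O(1)$ colours. Every piece has $O(1)$ points, ancestors and descendants. Every auxiliary colour occurs on $O(1)$ points. The anchors of each selector have a common colour.
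\end{lemma}

\begin{proof}
\emph{Toggles.} A \emph{toggle} with corners $(t,z,z')$ consists of the lines $tz,tz',zz'$, a colour carried by their six points, and a bridge of that colour with ends $t$ and $z\circ z'$. The bridge can be laid through $z$ or through $z'$. In both cases it occupies the line $zz'$ and the positions at $t,z,z',z\circ z'$. In the first case it also occupies $tz$ and the position at $t\circ z$. In the second it also occupies $tz'$ and the position at $t\circ z'$. We call $t\circ z$ and $t\circ z'$ the \emph{marks}.

\smallskip
\emph{Switchers.} A \emph{link} between positions $P,P'$ is a family of bridges with two states which occupy the same positions, except that one occupies $P$ and the other occupies $P'$. We construct a link between $(p,c)$ and $(p',c)$ for any two given points $p,p'$ of colour $c$.

Fix a $4$-regular bipartite graph $\Gamma$ of girth at least $10$, with classes $A,B$. Fix a cyclic order of the edges at each node, and let $g^v$ be the successor of the edge $g$ at the node $v$. Take a point $x_g$ for each edge $g$. For $g=ab$ with $a\in A$ and $b\in B$ put
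\[
y_g=x_{g^a},\qquad w_g=x_{g^b},\qquad u_g=y_g\circ w_g,\qquad z_g=x_g\circ u_g,
\]
with one exception. We fix an edge $g_0$ at a node $a_0\in A$, let $g_1=g_0^{a_0}$, and take $x_{g_1}=p$ but $y_{g_0}=p'$. All $x_g$ with $g\ne g_1$ are free. Give $a_0$ the colour $c$, and every other node its own auxiliary colour. For each $g=ab$ take a toggle with corners $(u_g,z_g,w_g)$ in the colour of $a$, and a toggle with corners $(u_g,z_g,y_g)$ in the colour of $b$. These points and lines form one piece, a \emph{switcher}, with anchors $p,p'$.

The two toggles of $g$ share the lines $e_g=\{u_g,z_g,x_g\}$ and $f_g=\{u_g,y_g,w_g\}$. We lay the bridges in one of the following two ways, simultaneously for all $g$. The table lists the shared line and the mark that are occupied.
\[
\begin{array}{c|cc}
 &\text{toggle of }a&\text{toggle of }b\\ \hline
\text{state }0& e_g,\ x_g& f_g,\ w_g\\
\text{state }1& f_g,\ y_g& e_g,\ x_g
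\end{array}
\]
Both states occupy every line once. The points of a toggle other than its marks belong to no other toggle of the same colour. Since $g\mapsto g^v$ permutes the edges at $v$, the marks occupied in the colour of $v$ are $\{x_g:g\ni v\}$ in both states. The only exception is $v=a_0$, where state $1$ has $p'$ in place of $p$. So this is a link.

We can also link the lines $tz$ and $tz'$, if the line $zz'$ is available. Take a toggle with corners $(t,z,z')$ in a new auxiliary colour, and a switcher that links its marks. In each state the switcher occupies the mark left by the toggle.

A \emph{chain} on positions $P_1,\dots,P_d$ consists of links between $P_j$ and $P_{j+1}$ for $j<d$. It can occupy all the $P_j$ except any prescribed one.

\smallskip
\emph{Selectors.} Let $1\le d\le40$. Suppose we have $d$ \emph{ports}, which are either positions $(z_j,c)$ in separate paths of length $0$, or lines $z_jy_j$ in separate paths of length $1$ without anchors. In the second case let $c$ be a new auxiliary colour. The \emph{selector} has anchors $z_j$ (and $y_j$), free points $u,u'$, and the lines
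\[
vz_j\ \ (j\le d)\quad\text{and}\quad z_j(v\circ z_{j+1})\ \ (j<d)\qquad\text{for }v\in\{u,u'\}.
\]
If the ports are lines, it also has the lines $uy_j$. Take a bridge of colour $c$ with ends $u,u'$. Laid through $z_j$, it occupies its ends and the $j$-th term of each of the five sequences
\[
(z_j,c),\qquad uz_j,\qquad u'z_j,\qquad (u\circ z_j,c),\qquad (u'\circ z_j,c).
\]
We can put a chain on any of these sequences, using the corners $(v,z_j,v\circ z_{j+1})$ to link $vz_j$ with $vz_{j+1}$.

If the ports are the positions $(z_j,c)$, put chains on all sequences but the first. If the ports are lines, put chains on all sequences but the second, and link $uz_j$ with $z_jy_j$ using the corners $(z_j,u,y_j)$. In this case we also attach to each $y_j$ a path of length $2$ in colour $c$, permanently occupied by one bridge. Its only purpose is to give all anchors a common colour. In both cases we get $d$ states. The $j$-th occupies the $j$-th port, no other port, and all other positions just introduced.

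\smallskip
\emph{Assembly.} Take the graph of Theorem~\ref{thm:template} and delete $m-h$ vertices of $Z$. Create a port for each remaining vertex of $Y\cup Z$, and call those from $Z$ flexible. For each vertex of $X$ carry out the selector construction on the adjacent ports. If any $h$ flexible ports are removed, a perfect matching of $X$ to the remaining ports tells us which states to use. The other assertions are immediate.
\end{proof}

From now on $K$ is an absolute constant bounding the number of points and the number of positions of any piece. Values of the anchors of a piece are \emph{admissible} if the piece is not a selector, or if they are distinct.

\begin{lemma}\label{lem:piece}
Choose a uniformly random outcome of a piece $\sigma$.
\begin{itemize}
\item[(a)] For any values of the anchors, each new point is uniform on $V$. If $F$ is $\alpha$-sparse and $\alpha\ge1/n$, the probability that some position falls in $F$ is $O(\alpha)$.
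\item[(b)] For admissible values of the anchors, $\sigma$ is proper with probability $1-O(1/n)$.
\item[(c)] If $\sigma$ is not a selector, then any two new points are independent given the anchors, or together depend on only one anchor.
\item[(d)] Let the anchors also be independent and uniform. Consider the points of $\sigma$, including its anchors and, for a selector, all points of its ports. Any two are independent. Two points of a line and a point off that line are mutually independent. For distinct points $a,b,b'$ and any $x\in V$ we have $\PP(b=b'\mid a=x)=O(1/n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Call the free points and anchors \emph{variables}. A point is \emph{sensitive} to a variable if it is a bijective function of that variable whenever the others are fixed.

We begin with (d). A \emph{plane} consists of independent uniform points $r,s,t$ together with $r\circ s$, $r\circ t$, $s\circ t$, $r\circ(s\circ t)$, and has the lines $rs$, $rt$, $st$, $r(s\circ t)$. Two points of one of these lines and any point off it determine $(r,s,t)$, so they are independent. If two of the seven values coincide, then $r,s,t$ lie in a common edge of $S$, and so do all seven values. Only $O(n)$ triples $(r,s,t)$ lie in an edge through a given vertex $x$. Hence (d) holds within a plane, and in particular within a line. It is therefore enough to prove the following statement.
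\begin{itemize}
\item[$(*)$] Any two or three distinct points lie on a line, or lie in a plane, or include one that is sensitive to a variable on which the others do not depend.
\end{itemize}
In each plane used below, a line of $\sigma$ through two of its points is one of its four lines.

In a path or a selector, each point is sensitive to all variables in its defining expression, and different points have different sets of variables. For a path these sets are singletons and consecutive pairs, which gives $(*)$. For a selector they are singletons, the pairs $\{v,z_j\}$, $\{u,y_j\}$, $\{z_j,y_j\}$, and the triples $\{v,z_j,z_{j+1}\}$. If three of these sets cover each element of their union at least twice, then the union is one of these sets or $\{u,z_j,y_j\}$. The three points then lie on a line or among the six points spanned by the corners $(v,z_j,v\circ z_{j+1})$ or $(z_j,u,y_j)$. This gives $(*)$.

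In a switcher, the seven points of the toggles of $g$ form a plane $\Pi_g$ generated by $z_g,y_g,w_g$. Call $\{x_g,y_g,w_g\}$ the \emph{block} of $g$. Each of the other four points of $\Pi_g$ is sensitive to at least two variables of the block. For example, $z_g\circ w_g$ is sensitive to $x_g$ and $y_g$. A block corresponds to a path with at most three edges in $\Gamma$, whose adjacent edges are consecutive in the cyclic order. The girth is large and the cyclic orders have length $4$. So two blocks share at most one variable, and no three blocks meet pairwise in three different variables.

Now take two or three points, not in one plane $\Pi_g$. If all are variables, $(*)$ is clear. Otherwise let $a\in\Pi_g$ be one that is not a variable. Any point outside $\Pi_g$ is sensitive to a variable outside the block of $g$. So we may assume that there are two other points $b,b'$, both outside $\Pi_g$. If $a$ does not satisfy the last alternative of $(*)$, then $b,b'$ are not variables, and their blocks meet the block of $g$ in different variables. These two blocks are then disjoint, so $b$ satisfies it. This proves (d).

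Part (c) is clear for paths. In a switcher the block containing $p'$ is disjoint from the blocks containing $p$, and (c) follows.

For (a), the descriptions above show that each new point is sensitive to a free point. They also show that each line has points $b,b'$ such that $b'$ is uniform given $b$ and the anchors. So each position falls in $F$ with probability at most $2\alpha$.

For paths and switchers, (a), (c) and (d) imply that, given the anchors, a new point coincides with another point with probability $O(1/n)$. Each line has at least two new points, so (b) follows. Finally, consider a selector with distinct anchors. With probability $1-O(1/n)$ the points $u,u',u\circ z_j,u'\circ z_j$ are distinct, and so are the six points of each toggle. This covers all pairs of new points with a common colour. Each line joins an anchor to a uniform point, so lines through different anchors agree with probability $O(1/n)$. Two lines through the same anchor are independent or lie in one triangle with corners $(v,z_j,v\circ z_{j+1})$, so the same holds for them. This proves (b).
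\end{proof}

\begin{lemma}\label{lem:greedy}
Let $\alpha\ge n^{-1/2}$, $\Delta\ge1$ and $\alpha\Delta\le\pi^2/\log n$, where $\pi\le1$. Consider at most $\alpha n^2$ pieces of a plan, each of whose anchors is new in one of them or has a given value. Let $F,R\subset\Omega$, and suppose that
\begin{itemize}
\item[(i)] $F$ is $\alpha$-sparse, each colour occurs on at most $\alpha n$ new points, and each vertex is the value of at most $\alpha n$ given anchors;
\item[(ii)] each point lies on at most $\Delta$ lines and anchors $O(1)$ selectors, and the given anchors of each selector have distinct values;
\item[(iii)] for all admissible values of its anchors, a random outcome of any of the pieces is proper and has all positions in $R$ with probability at least $\pi$.
\end{itemize}
Then there are outcomes that map the positions to distinct elements of $R\setminus F$, and these elements form an $O(\alpha\Delta/\pi)$-sparse set.
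\end{lemma}

\begin{proof}
Treat the pieces in order. Choose a uniformly random outcome among the proper ones which use only unused elements of $R\setminus F$ and keep the anchors of every selector distinct. As long as the used set is $O(\alpha\Delta/\pi)$-sparse, Lemma~\ref{lem:piece}(a) shows that at least a $\pi/2$ fraction of all outcomes qualify. A piece then puts a new point at a given vertex with conditional probability $O(1/(\pi n))$. By Chernoff's bound, with positive probability every vertex receives $O(\alpha n/\pi)$ new points. By (i) and (ii) the used set then stays $O(\alpha\Delta/\pi)$-sparse to the end.
\end{proof}

\subsection{Formal Proof}

We first normalise the family. Add loose paths on $n$ vertices to it until $e(S)-\sum_ce(T_c)<n/2$. Then, while two members have at most $(n+1)/2$ vertices each, merge them by identifying two vertices of degree $1$. This destroys at most four hinges, so it preserves the hypotheses, and a packing of the new family gives one of the old. We may thus assume $n/4\le q\le n$.

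\medskip\noindent\textbf{Constants.}
Let $\theta=1/(10K)$, and let $\gamma_0$ be given by Lemma~\ref{lem:match} for $r=K+5$ and $\theta_0=\theta/30$. Choose $\eps\ll\nu\ll\gamma\ll\gamma_0,\theta$, and put
\begin{gather*}
\Delta=2n^{\eps},\qquad \rho=n^{-400\eps},\qquad \alpha=n^{-\nu/2},\qquad s=n^{\gamma},\\
\zeta=s^{-1/5},\qquad \delta=s^{-1/4},\qquad \beta=s^{-1/2},\qquad \eta=s^{-3},\qquad \mu=n^{-\theta/10},\qquad \kappa=n^{-\theta}.
\end{gather*}

\medskip\noindent\textbf{Properties of the hypertrees.}

\begin{claim}\label{claim:tree}
Each $T_c$ is described by a plan of paths, whose points and lines are the vertices and edges of $T_c$, such that every piece has $O(\log n)$ ancestors. At least $n^{1-300\eps}$ pieces are connectors of length $7$, and at least $n^{1-300\eps}$ pieces have no anchors and consist of the two edges at a hinge.
\end{claim}

\begin{proof}
Root $T_c$. Greedily choose $n^{1-300\eps}$ hinges at distance more than $200$ from each other and from the root. The two edges at a chosen hinge form a path whose three inner vertices lie in no other edge. Make it a piece without anchors, and make the seven edges above its upper end a connector.

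We use heavy paths as in \cite{ST}. For each vertex with children, select a child with the largest subtree. The selections form \emph{heavy paths}, and a path to the root changes heavy path at most $\log_2n$ times. Take a maximal family of subpaths of heavy paths which have length $7$ and are edge-disjoint from each other and from the earlier pieces. Make them connectors. Make their lower ends, and the root, paths of length $0$. Make each remaining edge a path of length $1$ anchored at its upper vertex. List first the pieces without anchors, and then the others from the top down. Each vertex is new in exactly one piece.

Call the points of pieces without anchors \emph{sources}. Any $100$ consecutive edges of a heavy path include $21$ consecutive edges that avoid the chosen hinges and their connectors. By maximality these contain a source. So the path from any vertex towards the root reaches a source within $O(\log n)$ steps. The ancestors of a piece are the pieces met along such a stretch and the pieces containing the lower ends of the connectors involved.
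\end{proof}

Give all points of this plan the colour $c$. By Claim~\ref{claim:tree}, only $O(n\log n/D)$ of its pieces have more than $D$ descendants. Those with more than $s$ descendants form the \emph{skeleton}, which is closed under taking ancestors.

Choose $n^{1-\nu}$ connectors of $T_c$ with at most $n^{301\eps}$ descendants each, and call them \emph{spare}. The spare connectors and their descendants are the \emph{late} pieces. They lie outside the skeleton. Let $h_c$ be the number of new points in late pieces of colour $c$, and let $h_0$ be the total number of lines in late pieces. Then $h_c=o(\alpha n)$ and $h_0=o(\alpha n^2)$.

\medskip\noindent\textbf{The complete plan.}
For each colour $c$ take the plan of Lemma~\ref{lem:absorber} with $(m,h)=(\rho n,h_c)$ and flexible positions of colour $c$. Take one more, with $(m,h)=(\rho n^2,h_0)$ and flexible lines. Replace the $O(\rho n^2)$ auxiliary colours by elements of $[q]$ so that
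\begin{itemize}
\item different colours within a piece stay different;
\item each element of $[q]$ is used $O(\rho n)$ times;
\item any two elements of $[q]$ occur together on at most $n^{1/4}$ points.
\end{itemize}
This can be done greedily. With a large enough implicit constant, the second rule excludes at most $q/2$ choices at any time. The first excludes $O(1)$ choices and the third $O(\rho n^{3/4})$.

There are $O(\rho n)$ bridges of colour $c$. For each of them delete a different hinge piece of $T_c$ outside the skeleton, and let the ends of the bridge take over the roles of its ends. Add $n-|V(T_c)|$ paths of length $0$ and colour $c$, which stand for the unused slots. Add to the skeleton $e(S)-\sum_ce(T_c)$ uncoloured paths of length $1$, which stand for the unused edges. The resulting plan has
\begin{equation}\label{eq:count}
n+h_c\text{ positions of colour }c\text{ for each }c,\qquad\text{and}\qquad e(S)+h_0\text{ lines}.
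\end{equation}
Each point lies on at most $\Delta$ lines.

\begin{claim}\label{claim:goal}
It is enough to choose outcomes that map the positions onto $\Omega$ so that every element is the value of one position, or of two positions at least one of which is flexible.
\end{claim}

\begin{proof}
Discard one flexible position at each element used twice. By \eqref{eq:count} we discard exactly $h_c$ positions of colour $c$ and $h_0$ lines. Lemma~\ref{lem:absorber} lays the bridges on the remaining positions of the absorbers. For each $c$, the bridges of colour $c$ and the remaining pieces of $T_c$ form a copy of $T_c$. Its vertices are distinct because no slot is repeated, and the copies are edge-disjoint because no edge is repeated.
\end{proof}

Embed the skeleton by Lemma~\ref{lem:greedy}, with $R=\Omega$, $F=\emptyset$, $\pi=1/2$, and $(\log n)^2/s$ in place of $\alpha$. Its positions occupy a $\beta$-sparse set $F_0$, which is fixed from now on.

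Pieces that are neither late nor in the skeleton are \emph{main}, and so are their new points and positions. There are $O(n^2)$ main pieces. Each has $O(\log n)$ ancestors and $O(s)$ descendants, and each main point has a colour. By \eqref{eq:count}, the main pieces and the skeleton together have exactly $n$ positions of each colour and $e(S)$ lines.

Let $\QQ$ be the distribution in which all main pieces have independent uniform outcomes. For a main piece $\tau$, let $\An(\tau)$ consist of $\tau$ and its main ancestors. Call $\tau$ \emph{good} if the positions of $\An(\tau)$ form a proper set and avoid $F_0$, and let $I(\tau)$ be the set of their values.

\begin{claim}\label{claim:ideal}
The distribution $\QQ$ has the following properties.
\begin{itemize}
\item[(a)] For each $\xi\in\Omega$, the sum of $\QQ(P=\xi)$ over main positions $P$ is at most $1+O(\beta\Delta)$.
\item[(b)] For $\xi\in\Omega$ and nonempty $B\subset\Omega\setminus\{\xi\}$,
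\[
\sum_\tau\QQ\bigl(\tau\text{ is good and }B\cup\{\xi\}\subset I(\tau)\bigr)\le\kappa^{|B|}.
\]
\item[(c)] Each main piece $\tau$ is good with probability $1-O(\beta\log n)$. This remains true conditionally on $a=x$, if $a$ is new in a piece of $\An(\tau)$ with no skeleton anchor, and $(x,c)\notin F_0$ for all colours $c$ of $a$.
\end{itemize}
\end{claim}

\begin{proof}
By Lemma~\ref{lem:piece}(a), each main point is uniform and independent of all earlier pieces. Any two main points are independent, unless they are the other two points of a line through a skeleton point. This follows by induction along the plan. Indeed, a piece with no skeleton anchor has independent uniform anchors, so Lemma~\ref{lem:piece}(d) applies to it. A piece with a skeleton anchor is a path, where the assertion is clear.

(a) For a slot the sum is at most $1$. Let $\xi$ be an edge. Each of the at most $n^2/6$ main lines without a skeleton point equals $\xi$ with probability $6/n^2$. At most $3\beta\Delta n$ main lines have a skeleton point in $\xi$, and each contributes at most $2/n$.

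(b) First let $B=\{\xi'\}$. Two positions $P,P'$ of $\An(\tau)$ satisfy
\[
\QQ(P=\xi,\,P'=\xi')=O(1/n)\bigl(\QQ(P=\xi)+\QQ(P'=\xi')\bigr),
\]
unless they involve only one point, or only points of one line. For positions in different pieces this is Lemma~\ref{lem:piece}(a). Within a piece it follows from Lemma~\ref{lem:piece}(d), or by inspection for a path with a skeleton anchor. Each position belongs to $O(s)$ sets $\An(\tau)$, so by (a) such pairs contribute $O(s\log n/n)$.

Pairs involving one point contribute $O(sn^{1/4}/n)$, by the choice of colours. In the remaining case $\xi$ or $\xi'$ is a slot, say of colour $c$, and $\xi,\xi'$ determine the edge which the line must equal. There are $O(\Delta n)$ candidate lines without a skeleton point, each with probability $O(n^{-2})$. There are $O(\Delta)$ candidate lines with a skeleton point, each with probability $O(1/n)$. They contribute $O(s\Delta/n)$. The total is at most $n^{-1/2}$, which proves (b) for $|B|\le5K$.

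If $B\subset I(\tau)$, then $|B|=O(\log n)$ and at least $|B|/K$ of the $O(\log n)$ pieces of $\An(\tau)$ hit $B$. So Lemma~\ref{lem:piece}(a) gives
\begin{equation}\label{eq:spread}
\QQ(B\subset I(\tau))\le n^{-0.9|B|/K}\qquad\text{for all }B\subset\Omega.
\end{equation}
Summing over $\tau$ proves (b) for $|B|>5K$.

(c) Expose $\An(\tau)$ piece by piece. While the exposed positions are proper, the anchors of the next piece are admissible, because the anchors of a selector share a colour. By Lemma~\ref{lem:piece}(a) and (b), that piece spoils goodness with probability $O(\beta)$. This proves the first assertion.

Now let $a$ be new in $\sigma$ and condition on $a=x$. Expose the ancestors of $\sigma$, then $\sigma$, then the rest. Since $a$ is independent of the ancestors, only the estimate for $\sigma$ needs a new proof. By Lemma~\ref{lem:piece}(d), the points of $\sigma$ are distinct with probability $1-O(1/n)$. Also, each other point is uniform, and each line joins a uniform point to $x$ or to an independent uniform point. So $\sigma$ meets $F_0$ with probability $O(\beta)$.

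If a position of $\sigma$ repeats an exposed element, then a new point $a'$ of $\sigma$ has the same value as a point $b$ of an exposed piece, possibly a skeleton anchor. We show that each such event has probability $O(1/n)$. For selectors, and whenever $b$ is an anchor of $\sigma$, this is Lemma~\ref{lem:piece}(d). If $b$ is a skeleton point, then it has the colour of $a$, so its value is not $x$, while any $a'\ne a$ is uniform. So let $b$ be main. The bound is clear if $a'=a$ or if $a,a'$ are independent given the anchors. Otherwise $a,a'$ depend on a single anchor $v$, by Lemma~\ref{lem:piece}(c). If $b$ is independent of $v$, then it is independent of $(a,a')$, and the bound follows. If not, then $v\circ b$ is a skeleton point with the colour of $a$, the piece $\sigma$ is a path, and $a\circ a'=v$. Then $a'=b$ would imply $x=v\circ b$, which is excluded.
\end{proof}

\medskip\noindent\textbf{Partition Lemma.}
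Join two main pieces if they lie in a common set $\An(\tau)$. This graph has maximum degree $O(s\log n)$, so it splits into $O(s\log n)$ independent sets. Sort the main pieces first by their number of ancestors and then by the independent set. This divides them into at most $s^2$ \emph{rounds}, such that parents come in earlier rounds and each $\An(\tau)$ has at most one piece in each round.

The \emph{label} of a main position records its round and whether it is flexible. Let $\ell(\xi,\lambda)$ be the sum of $\QQ(P=\xi)$ over main positions $P$ with label $\lambda$. Independently for each $\xi\in\Omega$, give $\xi$ the label $\lambda$ with probability
\[
p(\xi,\lambda)=\frac{\ell(\xi,\lambda)+\eta}{1+\delta/2},
\]
and no label with the remaining probability. This is possible by Claim~\ref{claim:ideal}(a). Let $R$ be the set of elements with a flexible label. All flexible positions are main, so $\PP(\xi\in R)\ge\rho/2$ for every $\xi$.

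Given the labels, consider the following \emph{experiment}, which treats the main pieces round by round. A piece with a failed parent fails. Any other piece takes a given outcome with probability
\begin{equation}\label{eq:weight}
(1-\delta)\,n^{-f}\prod_{P}\frac{\mathbf 1[\xi_P\text{ has label }\lambda_P]}{p(\xi_P,\lambda_P)}
\end{equation}
if that outcome is proper and avoids $F_0$, and it fails with the remaining probability. Here $f$ is its number of free points, $P$ runs over its positions, and $\xi_P,\lambda_P$ are the value and the label of $P$. A piece that does not fail is \emph{placed}. Pieces of the same round act independently, so they may collide. Pieces of different rounds cannot collide.

We follow several statistics of the experiment. Let $U_\xi$ count the placed pieces that use $\xi$, and let $U_{\xi\xi'}$ count those that use both $\xi$ and $\xi'\ne\xi$. Let $N_c$ count the positions of colour $c$ in placed pieces. We also define four multisets of pairs $(\tau,a)$, where $\tau$ is a main piece and $a$ is a main point:
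\begin{itemize}
\item $J_1$ has a pair $(\tau,a)$ for each position $(a,c)$ of $\tau$;
\item $J_2$ has a pair $(\tau,a)$ for each line of $\tau$ through $a$;
\item $J_3$ has the pair $(\tau,a)$ if $a$ is an anchor of $\tau$;
\item if $a$ is new in $\tau$, then $J_4$ has a pair $(\tau,a)$ for each main or late piece anchored at $a$.
\end{itemize}
Each $J_i$ has size $O(n^2)$, and each piece and each point occurs in it $O(\Delta)$ times. Let $N_{i,x}$ count the pairs $(\tau,a)\in J_i$ such that $\tau$ is placed and $a$ has the value $x$.

\begin{lemma}\label{lem:partition}
The labels can be chosen so that the following hold, where expectations refer to the experiment.
\begin{itemize}
\item[(a)] For each main piece and all values of its anchors, the numbers \eqref{eq:weight} have sum at most $1$. So the experiment is well defined.
\item[(b)] $\EE U_\xi\le1-\delta/2$ and $\EE U_{\xi\xi'}\le\mu^{1/2}$ for all $\xi\ne\xi'$.
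\item[(c)] $\EE N_c\ge(1-\zeta/4)n$ and $\EE N_{i,x}=|J_i|/n\pm\zeta n/4$ for all $c,i,x$.
\item[(d)] Condition (iii) of Lemma~\ref{lem:greedy} holds with $\pi=\rho^{K+1}$ for all pieces of the plan, and for connectors of lengths $3$ and $4$ in any one colour.
\item[(e)] For each edge $e$ of $S$ there are at least $\rho^4n$ colours $c$ with $e\times\{c\}\subset R$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:conc} polynomially many times and take a union bound. Each factor in the product \eqref{eq:weight} has mean $1$ and is at most $2/\eta\le\kappa^{-1/2}$.

(a) By Lemma~\ref{lem:piece}(a), a random outcome uses a given element with probability $O(1/n)\le\kappa^K$. So Lemma~\ref{lem:conc} bounds the sum by $(1-\delta)(1+\mu)\le1$.

For (b) and (c), note that a joint outcome of $\An(\tau)$ can occur in the experiment only if it makes $\tau$ good. Its probability is then its $\QQ$-probability, times $(1-\delta)^{|\An(\tau)|}$, times one factor from \eqref{eq:weight} for each element of $I(\tau)$. So all the expectations have the form considered in Lemma~\ref{lem:conc}.

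(b) Fix the label $\lambda$ of $\xi$ and take the factor $1/p(\xi,\lambda)$ out of $\EE U_\xi$. The remaining sum has total weight at most $(1-\delta)\ell(\xi,\lambda)$. By Claim~\ref{claim:ideal}(a) and (b) it satisfies the hypothesis of Lemma~\ref{lem:conc}. Thus
\[
\EE U_\xi\le\frac{(1-\delta)\ell(\xi,\lambda)+\mu}{p(\xi,\lambda)}\le(1-\delta)(1+\delta/2)\le1-\delta/2.
\]
Taking out two factors gives $\EE U_{\xi\xi'}\le(2/\eta)^2(\kappa+\mu)\le\mu^{1/2}$ in the same way.

(c) For $N_c/n$ the hypothesis of Lemma~\ref{lem:conc} follows from \eqref{eq:spread}. The total weight is $1-O(\delta\log n)$ by Claim~\ref{claim:ideal}(c).

Now consider $N_{i,x}/(\Delta n)$. If a pair $(\tau,a)$ is counted, then $I(\tau)$ contains a slot $(x,c)$. So the weight of the terms containing a nonempty set $B$ is at most
\[
O(1/n)\sum_{c}\sum_\tau\QQ\bigl(\tau\text{ is good and }B\cup\{(x,c)\}\subset I(\tau)\bigr).
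\]
By Claim~\ref{claim:ideal}, the inner sum is at most $\kappa^{|B|}$ if $(x,c)\notin B$, and is $O(s\kappa^{|B|-1})$ for the at most $|B|=O(\log n)$ other colours. So the weight is $O(\kappa^{|B|})$, and Lemma~\ref{lem:conc} applies. The conditional part of Claim~\ref{claim:ideal}(c) covers all but $O(\beta\Delta^2n^2)$ pairs of $J_i$. Hence
\[
\EE N_{i,x}=|J_i|/n\pm O(\beta\Delta^2+\delta\log n+\mu\Delta)\,n=|J_i|/n\pm\zeta n/4.
\]

(d) Argue as in (a), with the factors $\mathbf 1[\xi\in R]/\PP(\xi\in R)\le2/\rho$. By Lemma~\ref{lem:piece}(b) the weighted sum over proper outcomes is at least $1/2$. So the required probability is at least $(\rho/2)^K/2\ge\pi$.

(e) This follows from Chernoff's bound.
\end{proof}

\medskip\noindent\textbf{Embedding of the hypertrees.}
Fix labels as in Lemma~\ref{lem:partition}.

\smallskip\noindent\textbf{Step 1.} Placing almost all main pieces.

\begin{claim}\label{claim:rounds}
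The experiment has a possible result without collisions in which $N_c\ge(1-\zeta/2)n$ and $N_{i,x}=|J_i|/n\pm\zeta n/2$ for all $c,i,x$.
\end{claim}

\begin{proof}
We fix the results of the rounds one at a time. Let $Y$ be one of the statistics $U_\xi$, $U_{\xi\xi'}$, $N_c/n$, $N_{i,x}/n$. Let $Y_t$ be its expectation when the experiment is continued from the results fixed in the first $t$ rounds. We maintain
\begin{equation}\label{eq:track}
Y_t=(1\pm n^{-\gamma_0})Y_{t-1}\pm n^{-1/3}.
\end{equation}
For $U_\xi$ and $U_{\xi\xi'}$ we require this only before the round named in the label of $\xi$, which is the only round in which $\xi$ can be used. There are at most $s^2$ rounds, so \eqref{eq:track} gives $Y_t=(1\pm1/s)Y_0\pm n^{-1/4}$.

Consider round $t$, and call its pieces \emph{active} if they have no failed parent. Form a multi-hypergraph whose vertices are the active pieces and the elements labelled with round $t$. Each possible outcome $o$ of an active piece $\sigma$ gives an edge, which consists of $\sigma$ and the elements used by $o$. Its weight $w(\sigma,o)$ is \eqref{eq:weight}.

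The weight at a piece is at most $1$. The weights at $\xi$ and at $\{\xi,\xi'\}$ are $(U_\xi)_{t-1}\le1$ and $(U_{\xi\xi'})_{t-1}\le\mu^{1/3}=n^{-\theta_0}$. By Lemma~\ref{lem:piece}(a), the weight at $\{\sigma,\xi\}$ is $O(\eta^{-K}/n)\le n^{-\theta_0}$.

Write $Y=\sum_\tau Y^\tau$, where $Y^\tau$ is the contribution of $\tau$. It depends only on $\An(\tau)$ and vanishes if a piece of $\An(\tau)$ fails. Let $\omega_Y(\sigma,o)$ be the sum, over all $\tau$ with $\sigma\in\An(\tau)$, of the expectation of $Y^\tau$ given the first $t-1$ rounds and the outcome $o$ of $\sigma$. For the statistics still being followed, this sum has $O(s)$ terms of size $O(\eta^{-K}/n)$. So $\omega_Y\le n^{-1/2}$.

Apply Lemma~\ref{lem:match} to these functions. Give the pieces covered by the matching $M$ the corresponding outcomes, and let the other pieces fail. Each $\An(\tau)$ has at most one piece in round $t$, and therefore
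\[
Y_t-Y_{t-1}=\omega_Y(M)-\sum w\,\omega_Y,\qquad \sum w\,\omega_Y\le Y_{t-1}.
\]
This proves \eqref{eq:track}. There are no collisions, since $M$ is a matching. After the last round, Lemma~\ref{lem:partition}(c) gives the claim.
\end{proof}

Let $L\subset\Omega$ be the set of elements used neither by the skeleton nor by a placed piece. We have $|J_1|\ge qn-\beta n^2$ and $|J_2|\ge3e(S)-O(\beta\Delta n^2)$. So the bounds on $N_c$, $N_{1,x}$ and $N_{2,x}$ show that $L$ is $\zeta$-sparse. The number of main positions of colour $c$ in failed pieces equals the number of slots of colour $c$ in $L$, and so is at most $\zeta n$. The number of placed points with value $x$ which anchor a failed or late piece is at most
\begin{equation}\label{eq:anchors}
N_{4,x}-N_{3,x}\le2h_0/n+\zeta n=o(\alpha n).
\end{equation}
Every element of $R'=R\setminus(L\cup F_0)$ is the value of exactly one placed position, and that position is flexible.

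\smallskip\noindent\textbf{Step 2.} Covering $L$.

For each slot $(x,c)\in L$ take a different spare connector $a_0,\dots,a_7$ of colour $c$, and give $a_3$ the value $x$. This uses at most half of the spare connectors of each colour.

Next go through the edges $e=\{x,y,z\}\in L$. Choose a colour $c$ which still has an unused spare connector, and for which the three slots of $e\times\{c\}$ lie in $R'$ and have not been taken for an earlier edge. In that connector give $a_3,a_4$ the values $x,y$, so that its middle line is $e$. Lemma~\ref{lem:partition}(e) offers $\rho^4n$ colours. Sparseness excludes $O(\zeta n)$ of them, and at most $2|L|/n^{1-\nu}=O(\zeta n^{1+\nu})$ have run out of spare connectors. So a choice always exists.

All of $L$ is now covered. What remains of each spare connector that we used is a pair of connectors of length $3$ or $4$.

\smallskip\noindent\textbf{Step 3.} Completing the embedding.

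Let $F$ consist of $L$, $F_0$ and the slots taken in Step 2. This set is $\alpha$-sparse. Apply Lemma~\ref{lem:greedy}, with $R$ and $\pi=\rho^{K+1}$, to the failed pieces and to what remains of the late pieces.

Each colour occurs on at most $\zeta n+h_c\le\alpha n$ of their new points. At each vertex, the given anchors consist of those counted in \eqref{eq:anchors}, at most $\beta n$ skeleton points, and at most $2\zeta n$ points from Step 2. The placed anchors of a selector have distinct values, since they share a colour. Condition (iii) is Lemma~\ref{lem:partition}(d), and $\alpha\Delta\le\pi^2/\log n$ because $\eps\ll\nu$.

So all remaining positions can be mapped to distinct elements of $R\setminus F\subset R'$. Every element of $\Omega$ is now used. It is used once, unless it is an element of $R'$ taken in Step 2 or Step 3, in which case it is used by a flexible position and by one other position. Claim~\ref{claim:goal} completes the proof of Theorem~\ref{thm:main}. \qed

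\begin{proof}[Proof of Corollary~\ref{cor:main}]
The loose path has $(n-3)/2$ hinges, so Theorem~\ref{thm:main} applies to it.

Let $T$ be a uniformly random hypertree on $[n]$, where $n=2k+1$. The number of hypertrees with degrees $d_1,\dots,d_n$ is $(n-2)!!\,(k-1)!/\prod_v(d_v-1)!$, and their total number is $t(n)=(n-2)!!\,n^{k-1}$; see \cite[Theorem 1.1]{Ba}. So $d_v-1$ is binomial with parameters $k-1$ and $1/n$. With probability $1-o(1)$ all degrees are at most $\log n$.

Let $X$ count the pairs of edges $\{u,w,z\},\{z,x,x'\}$ in which $z$ has degree $2$ and $w,x,x'$ have degree $1$. Different pairs give different hinges $z$. For $n\ge9$ their sets $\{w,z,x,x'\}$ are disjoint, and deleting them leaves a hypertree that contains the vertices $u$. For $j=1,2$, the $j$-th factorial moment of $X$ is therefore
\[
\frac{n!}{2^j\,(n-4j)!}\,(n-4j)^j\,\frac{t(n-4j)}{t(n)}=(1+o(1))\Bigl(\frac{n}{2e^2}\Bigr)^j.
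\]
By Chebyshev's inequality, $T$ has at least $n/20$ hinges with probability $1-o(1)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Concluding remarks}

A hypertree with at most $n-3n^{1-\eps}$ vertices can be given enough hinges by attaching a loose path. So any $\lfloor n/3\rfloor$ such hypertrees of maximum degree at most $n^\eps$ can be packed into every large Steiner triple system on $n$ vertices. For these degrees this is a packing version of Conjecture~\ref{conj:ER} with a polynomial error term.

Two natural questions are not settled by our argument. The first is whether the hypothesis on hinges can be dropped from Theorem~\ref{thm:main} if each hypertree has at most $n-C$ vertices, for an absolute constant $C$. Remark~\ref{rem:sharp} shows that $C=0$ is impossible. The second is whether every Steiner triple system contains a single copy of every hypertree on at most $n-C$ vertices, with no restriction on the degrees.

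\end{document}
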